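\documentclass[a4paper,11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Z}{\mathbb{Z}}
\title{Optimal worst-case bounds for Shellsort-type algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that if Shellsort is interleaved with linear-time bubble passes, then suitable gaps sort every array of length $N$ in $O(N(\log N/\log\log N)^2)$ comparisons. This improves on Pratt's $O(N\log^2N)$ and meets the lower bound of Plaxton, Poonen and Suel, so it determines the worst-case complexity of Shellsort-type algorithms. For ordinary Shellsort we determine the best worst-case exponent for every fixed number $p$ of passes: the optimal cost is $\Theta_p(N^{1+1/\nu_p})$, where $\nu_p$ is given by an explicit recursion and $\sqrt p-2\le\nu_p\le\sqrt p$. Both results come from Zang's observation that a unit complex number $z$ with $z^h$ close to $1$ for the large gaps $h$ obstructs sorting, together with converses to it.
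\end{abstract}

\section{Introduction}
Shellsort \cite{Shell} sorts an array by running insertion sort on the residue classes modulo $h$, for each gap $h$ of a prescribed sequence. The best known worst-case bound is Pratt's $O(N\log^2N)$, obtained in \cite{Pratt} from the gaps $2^a3^b$. Shorter sequences were studied by Sedgewick \cite{Sed86} and by Incerpi and Sedgewick \cite{IS85}. With $p$ passes the cost can be made $O(pN^{1+O(1/\sqrt p)})$. In particular, Chazelle's version of Pratt's sequence, which uses the products of two consecutive integers (see \cite{IS85,Sed96}), gives the exponent $1+(\sqrt2+o(1))/\sqrt p$. There are also variants which do only a linear amount of work in a pass, such as the bubble passes of Dobosiewicz \cite{Dob} and the shaker passes of Incerpi and Sedgewick \cite{IS87}.

In the other direction, Plaxton, Poonen and Suel \cite{PPS,Poonen,PS} proved that $p$ passes cost $\Omega(N^{1+c/\sqrt p})$ in the worst case for some $c>0$, and that any number of passes cost $\Omega(N(\log N/\log\log N)^2)$. The gaps need not be decreasing. Poonen \cite{Poonen} showed that these bounds extend to a wider class of \emph{Shellsort-type} algorithms, in which a pass need not sort its residue classes completely. For Shellsort networks with decreasing gaps, Cypher \cite{Cypher} proved the larger bound $\Omega(N\log^2N/\log\log N)$. Two questions are left by this work. Can a Shellsort-type algorithm be faster than Pratt's? And what is the true exponent for $p$ passes?

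Recently Zang \cite{Zang} attached to a permutation $\sigma$ the potential $\sum_i\sigma(i)z^i$. If $z^h$ is close to $1$ for all large gaps $h$, a situation we call \emph{resonance}, then the large gaps hardly change the potential and the small gaps are left with much to do. Zang found such $z$ by Diophantine approximation and deduced lower bounds for Tokuda's sequence and its relatives; see also \cite{Liu,ZN}. On the average case, Du and Wan \cite{DW} proved that random gaps give expected cost $O(N\log N)$, and related results appear in \cite{Pang,Yu}. These papers do not narrow either of the two worst-case questions. Neither do the $O(N\log N)$ algorithms of Goodrich \cite{G11,G14}, whose passes do not compare keys at a fixed distance.

Here we answer both questions. We give a deterministic Shellsort-type algorithm with worst-case cost $O(N(\log N/\log\log N)^2)$, which is optimal (see theorem 2 and corollary 2, section 2). It is ordinary Shellsort on a decreasing gap sequence, interleaved with bubble passes at somewhat smaller gaps. We then determine the least worst-case cost of ordinary Shellsort with $p$ passes up to a factor polynomial in $p$, uniformly in $N$ (see corollary 3, section 2). For instance, the optimal exponents for four, five and six passes are $11/7$, $35/23$ and $28/19$, and the best constant $c$ above is $1$. We do not decide whether ordinary Shellsort, with no bubble passes, can run in $o(N\log^2N)$ time.

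Our approach is to treat resonance as the only obstruction to sorting. We evaluate a potential of Zang's kind at all $q$th roots of unity at once, and show that $O(\log N/\log\log N)$ gaps without a common resonance are enough to shrink the disorder of any array by a power of $\log N$. Unlike bounds from the Frobenius problem, this estimate survives when the array is only approximately sorted for each gap, and a bubble pass achieves that much in linear time. For the lower bound we use a resonance whose precision is allowed to vary with the gap, and it turns out to match what random gaps achieve.

\subsection{Notations}
An array is a permutation $\sigma$ of $1,\dots,N$, where $N\ge2$. It is \emph{$h$-sorted} if $\sigma(i)<\sigma(i+h)$ whenever both positions exist. We write $\|r\|$ for the distance from $r$ to the nearest integer and $r_+=\max(r,0)$. Logarithms are natural, and implied constants are absolute unless a subscript says otherwise. We often use that $4\|\theta\|\le|z-1|\le2\pi\|\theta\|$ for $z=\exp(2\pi\mathrm{i}\theta)$.

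\begin{definition}
A compare-exchange at distance $h$ compares the keys in positions $i$ and $i+h$ and swaps them if they are out of order. An \emph{insertion pass} with gap $h$ runs insertion sort on each residue class modulo $h$, each shift being counted as a swap. A \emph{bubble pass} with gap $h$ performs one compare-exchange on $(i,i+h)$ for $i=1,\dots,N-h$, in this order. Passes with $h\ge N$ do nothing and are omitted.
\end{definition}

\begin{definition}\label{def:type}
A \emph{Shellsort-type algorithm} for length $N$ has a list of gaps, fixed in advance, in any order and possibly with repetitions. It sorts every input by making one pass for each gap. A pass with gap $h$ consists of at least $N-h$ compare-exchanges at distance $h$, and for every $d$ it takes $d$-sorted arrays to $d$-sorted arrays.
\end{definition}

Both insertion passes and bubble passes qualify, by lemma \ref{lem:basic}(b) below.

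\begin{definition}
A \emph{profile} is a function $f:\Z\to\{0,1\}$ which is $0$ far to the left and $1$ far to the right. A \emph{step} is a nondecreasing profile, and $f^*$ is the unique step with $\sum_i(f(i)-f^*(i))=0$. Let $\Delta(f,g)$ be the number of positions where $f$ and $g$ differ, and put
\[
M(f)=\tfrac12\Delta(f,f^*),\qquad \inv_d(f)=\#\{i:f(i)>f(i+d)\},\qquad \Phi(f)=\sum_{d\ge1}\inv_d(f).
\]
The profiles $f_1,\dots,f_N$ of an array $\sigma$ are defined by letting $f_v(i)=1$ exactly when $i>N$, or when $1\le i\le N$ and $\sigma(i)>v$.
\end{definition}

Insertion passes and bubble passes act on a profile through any finite window which has only zeros to its left and only ones to its right. The result does not depend on the window, and applying a pass to $\sigma$ applies it to each $f_v$. The array is $d$-sorted if and only if $\inv_d(f_v)=0$ for all $v$.

\begin{definition}
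For $K\ge2$, a \emph{$K$-batch} $(q;h_1,\dots,h_n)$ consists of a prime $q$ and integers $q\le h_j<2q$, not necessarily distinct, such that for every integer $a$ not divisible by $q$ we have $\|ah_j/q\|\ge1/K$ for at least half of the indices $j$. Its \emph{members} are $q,h_1,\dots,h_n$.
\end{definition}

\begin{definition}\label{def:nu}
Let $W(N,p)$ be the least worst-case number of comparisons of ordinary Shellsort (insertion passes only) with at most $p$ gaps. Let $\nu_p$ be the largest $\nu\ge1$ for which there are reals $0=y_1\le y_2\le\dots\le y_p$ such that for every $k$,
\begin{equation}\label{eq:nu}
y_k+1\ge\nu\qquad\text{or}\qquad\sum_{l>k}(y_k+1-y_l)_+\ge y_k+1.
\end{equation}
\end{definition}

\section{Main Results}

The first theorem is our converse to the resonance bound of \cite{Zang}. It says that a profile which is nearly sorted for the members of a batch is close to a step.

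\begin{theorem}\label{thm:core}
Let $(q;h_1,\dots,h_n)$ be a $K$-batch, let $f$ be a profile, and put $I=\frac1n\sum_j\inv_{h_j}(f)$. Then
\begin{equation}\label{eq:core}
M(f)\le K^2(2q+I)+\sqrt{\inv_q(f)\,\Phi(f)/q}.
\end{equation}
If moreover $\inv_q(f)=I=0$, then
\begin{equation}\label{eq:exact}
\Phi(f)\le51K^4q^2.
\end{equation}
\end{theorem}

We need some elementary facts about profiles. They are standard in substance, and we prove them in the appendix.

\begin{lemma}\label{lem:basic}
Let $f$ be a profile.
\begin{itemize}
\item[(a)] Swapping a $1$ with a $0$ lying $h$ places to its right lowers $\Phi$ by exactly $h$, preserves $f^*$ and does not increase $M$. Also $M(f)^2\le\Phi(f)$, and $M(f)\le\Delta(f,e)$ for every step $e$.
\item[(b)] No insertion pass or bubble pass increases $\inv_d(f)$, for any $d$.
\item[(c)] A bubble pass with gap $h$ lowers $\Phi(f)$ by at least $h\inv_h(f)$.
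\item[(d)] An insertion pass with gap $h$ on an array makes at most $N+\frac4h\sum_{v=1}^NM(f_v)$ comparisons.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of theorem \ref{thm:core}]
For $U\subseteq\Z/q\Z$ and $z^q=1$, define the potential $P_U(z)=\sum_{r\in U}z^r$. Translating $U$ by $h$ multiplies it by $z^h$, so Parseval's identity gives
\[
\sum_{z\ne1}|P_U(z)|^2=|U|(q-|U|),\qquad \sum_{z\ne1}|P_U(z)|^2|z^h-1|^2=2q\,|(U+h)\setminus U|,
\]
with both sums over $q$th roots of unity. For each $z\ne1$, the definition of a batch shows that the mean of $|z^{h_j}-1|^2$ over $j$ is at least $8/K^2$. Hence
\begin{equation}\label{eq:expand}
\frac1n\sum_{j=1}^n|(U+h_j)\setminus U|\ge\frac2{K^2}\min(|U|,q-|U|).
\end{equation}

Let $g$ be the result of an insertion pass with gap $q$ on $f$. For $r\in\Z/q\Z$ let $G(r)$ be the first position in the class $r$ where $g$ is $1$. Thus a position $i$ in this class has $g(i)=1$ exactly when $i\ge G(r)$. For $t\in\Z$ put
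\[
U_t=\{r:G(r)\le t\},\qquad w_t=\min(|U_t|,q-|U_t|),
\]
and let $\mu$ be the least integer with $|U_\mu|>q/2$. Summing separately over $t<\mu$ and $t\ge\mu$ gives $\sum_tw_t=\sum_r|G(r)-\mu|$.

The positions of the class $r$ counted by $\inv_h(g)$ are those with $G(r)\le i<G(r+h)-h$. Both endpoints are congruent to $r$, so there are exactly $(G(r+h)-h-G(r))_+/q$ of them. Therefore
\[
\sum_t|(U_t+h)\setminus U_t|=\sum_r(G(r+h)-G(r))_+\le q\,(h+\inv_h(g)).
\]
Average this over $h=h_1,\dots,h_n$. By \eqref{eq:expand} and lemma \ref{lem:basic}(b) we get $\sum_tw_t\le\frac12K^2q(2q+I)$. Comparing $g$ with the step whose first $1$ is at $\mu$, and using lemma \ref{lem:basic}(a),
\[
M(g)\le\sum_r\Big(\frac{|G(r)-\mu|}q+1\Big)\le K^2(2q+I).
\]

Now let $J_r$ be the number of inversions of $f$ inside the class $r$. The insertion pass makes $\sum_rJ_r$ swaps, each lowering $\Phi$ by $q$, so $\sum_rJ_r\le\Phi(f)/q$. At most $\inv_q(f)$ of the $J_r$ are nonzero. Sorting the class $r$ changes at most $2\sqrt{J_r}$ positions, by lemma \ref{lem:basic}(a) applied to that class. Since $f^*=g^*$, the Cauchy--Schwarz inequality gives
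\[
M(f)-M(g)\le\tfrac12\Delta(f,g)\le\sum_r\sqrt{J_r}\le\sqrt{\inv_q(f)\Phi(f)/q},
\]
which proves \eqref{eq:core}.

For \eqref{eq:exact} we use the usual passage from expansion to concentration \cite{AM}. Now $f=g$ and $G(r+h_j)\le G(r)+h_j$ for all $r,j$. So $U_t+h_j\subseteq U_{t+2q}$, and \eqref{eq:expand} gives $|U_{t+2q}|\ge|U_t|+2w_t/K^2$. With $\gamma=1-K^{-2}$, it follows that $w_{t+2q}\le\gamma w_t$ when $t\ge\mu$, and that $w_t\le\gamma w_{t+2q}$ when $t+2q<\mu$. For an integer $s\ge0$, the number of $r$ with $|G(r)-\mu|>2qs$ is therefore $w_{\mu+2qs}+w_{\mu-1-2qs}\le q\gamma^s$, and
\[
\sum_r(G(r)-\mu)^2\le4q^3\sum_{s\ge0}(2s+1)\gamma^s\le8K^4q^3.
\]
An inversion with its $1$ in the class $r$ and its $0$ in the class $r'$ has both positions in $[G(r),G(r'))$. Hence
\[
\Phi(f)\le\sum_{r,r'}\Big(\frac{|G(r)-\mu|}q+\frac{|G(r')-\mu|}q+1\Big)^2\le3(16K^4q^2+q^2)\le51K^4q^2.\qedhere
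\]
\end{proof}

The two estimates have different uses. The second needs insertion passes, but controls $\Phi$. The first controls only $M$, but bubble passes are enough for it:

\begin{corollary}\label{cor:bubble}
Let $(q;h_1,\dots,h_n)$ be a $K$-batch with $n\ge K^4$. Apply to a profile $f$ the bubble passes with gaps $h_1,\dots,h_n$, followed by $n$ bubble passes with gap $q$. The result $f'$ satisfies
\[
M(f')\le2K^2q+\frac{2\Phi(f)}{q\sqrt n}.
\]
\end{corollary}

\begin{proof}
By lemma \ref{lem:basic}(b), every intermediate profile has $\inv_h$ at least $\inv_h(f')$. So by lemma \ref{lem:basic}(c), each pass with gap $h$ lowers $\Phi$ by at least $q\inv_h(f')$. Adding over the $2n$ passes gives
\[
\frac1n\sum_j\inv_{h_j}(f')+\inv_q(f')\le\frac{\Phi(f)}{nq}.
\]
Now apply \eqref{eq:core} to $f'$, using $\Phi(f')\le\Phi(f)$ and $K^2\le\sqrt n$.
\end{proof}

Batches exist by the familiar union bound for random Cayley graphs (compare \cite{AR}). Since we ask for rather weak expansion, fewer than $\log q$ gaps suffice when $K$ is large.

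\begin{lemma}\label{lem:exist}
Let $K\ge144$, let $q\ge K$ be prime and let $n\ge4\log(2q)/\log K$. If $h_1,\dots,h_n$ are independent uniform integers in $[q,2q)$, then $(q;h_1,\dots,h_n)$ is a $K$-batch with probability at least $1/2$.
\end{lemma}

\begin{proof}
Fix $1\le a<q$. Each $ah_j$ is uniform modulo $q$, so $\|ah_j/q\|<1/K$ with probability at most $2/K+1/q\le3/K$. The probability that this happens for more than half of the $j$ is at most $2^n(3/K)^{n/2}\le K^{-n/4}\le1/(2q)$. Sum over $a$.
\end{proof}

We can now describe the algorithm. The bubble passes reduce $M$, which makes the next insertion passes linear in cost. Those in turn reduce $\Phi$, which makes the next bubble passes effective. Keeping a quadratic potential small scale by scale is also the plan of the average-case proofs in \cite{DW,Yu}, and \cite{Yu} applies Fourier analysis to the profiles. In those papers each random gap is independent of the array it acts on, whereas here the input may depend on all the gaps.

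\begin{theorem}\label{thm:alg}
For every $N$ there is a fixed list of insertion passes and bubble passes which sorts every array of length $N$ with $O(N(\log N/\log\log N)^2)$ comparisons as $N\to\infty$. The gaps of the insertion passes are strictly decreasing.
\end{theorem}

\begin{proof}
Put
\[
K=\lfloor(\log N)^{1/20}\rfloor,\qquad m=\lceil\log N/\log K\rceil,\qquad n=8m.
\]
We may take $N$ so large that $K\ge144$ and $n\ge K^{16}$. For $1\le k\le m$ choose a prime $K^k<q_k\le2K^k$. By lemma \ref{lem:exist} there is a $K$-batch $H_k$ with prime $q_k$ and $n$ further members. All its members lie in $(K^k,4K^k)$. For $k=m-1,m-2,\dots,3$, stage $k$ of the algorithm is as follows.
\begin{enumerate}
\item Make the $2n$ bubble passes of corollary \ref{cor:bubble} for the batch $H_{k-2}$.
\item Make an insertion pass for each distinct member of $H_k$, in decreasing order.
\end{enumerate}
After stage $3$, make an insertion pass with gap $1$. This last pass ensures that the output is sorted.

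When stage $k$ begins, the array is $h$-sorted for every member $h$ of $H_{k+1}$. For $k=m-1$ this holds because these members exceed $N$. For smaller $k$ it follows from step 2 of the preceding stage and lemma \ref{lem:basic}(b). So by \eqref{eq:exact}, every profile of the array has $\Phi\le204K^{2k+6}$. By corollary \ref{cor:bubble}, after step 1 every profile has
\[
M\le4K^k+\frac{408K^{2k+6}}{K^{k-2}\sqrt n}\le412K^k.
\]
This remains true throughout step 2, where all gaps exceed $K^k$. By lemma \ref{lem:basic}(d), each insertion pass of the stage makes $O(N)$ comparisons. Each bubble pass makes fewer than $N$. The stages therefore cost $O(Nmn)=O(N(\log N/\log\log N)^2)$ in total.

After stage $3$, applying \eqref{eq:exact} to $H_3$ shows that every profile has $M^2\le\Phi=O(K^{10})$. So the last pass costs $O(NK^5)=O(N\log N)$.
\end{proof}

The table of gaps depends only on $N$. The algorithm uses only $H_1,\dots,H_{m-1}$, whose primes are below $2N$, and a candidate batch can be checked in $O(nq)$ arithmetic operations. Sampling as in lemma \ref{lem:exist} thus produces a verified table in expected $O(N\log N/\log\log N)$ operations, which is less than the bound for one sort. We have not tried to make the constants practical.

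We turn to lower bounds. As in \cite{PPS,Poonen}, we look for an input which is sorted for all large gaps but still has many inversions. As in \cite{Zang}, we obtain it from a resonance supplied by the pigeonhole principle. The gain comes from asking for precision $h/A$ at the gap $h$, where $A$ is the scale of the disorder, instead of the same precision at every gap.

\begin{theorem}\label{thm:res}
Let $L$ be the set of gaps of a Shellsort-type algorithm for length $N$. Suppose that $x\ge1$ and $0<A\le N$ satisfy
\[
V_x(A):=A\prod_{h\in L,\ x<h<A}\frac hA>104.
\]
Then some input makes the algorithm perform at least $NA/(1014x)$ swaps.
\end{theorem}

\begin{proof}
Note that $A>104$. For each $h$ in the product, place an arc of length $h/A$ in $\mathbb R/\Z$, uniformly and independently. Let $E$ be the set of $\theta\in\mathbb R/\Z$ such that each $\theta h$ lies in its arc. The expected measure of $E$ is $V_x(A)/A>104/A$. So for some placement, $E$ contains two points at distance at least $52/A$. Their difference $\theta$ satisfies
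\[
\|\theta\|\ge52/A,\qquad\|\theta h\|\le h/A\quad\text{for all }h\in L\text{ with }h>x,
\]
the second inequality being trivial for $h\ge A$. Let $z=\exp(2\pi\mathrm i\theta)$, let $\omega$ be uniform on the unit circle, and put
\[
F(i)=i+\frac A{2\pi}\operatorname{Re}(\omega z^i).
\]
Let $\sigma(i)$ be the rank of $F(i)$ among $F(1),\dots,F(N)$, equal values being ranked from left to right. For a gap $h>x$ we have $F(i+h)-F(i)\ge h-A\|\theta h\|\ge0$. Thus $\sigma$ is $h$-sorted. It stays so after every pass, and hence passes with gaps above $x$ make no swaps.

Put $D=\lfloor A/13\rfloor\ge A/26$. Then $|\sum_{d=1}^Dz^d|\le1/(2\|\theta\|)\le D/4$, so the mean of $|z^d-1|^2$ over $1\le d\le D$ is at least $3/2$. Each term is at most $4$, so at least $D/6$ of these $d$ have $|z^d-1|\ge1$. For such a $d$ and any $i$, with probability at least $1/3$ we have
\[
F(i)-F(i+d)=\frac A{2\pi}\operatorname{Re}\big(\omega z^i(1-z^d)\big)-d\ge\frac A{4\pi}-d>0.
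\]
So for some $\omega$ the array has at least $D(N-D)/18\ge NA/507$ inversions. A swap at distance at most $x$ removes fewer than $2x$ of them.
\end{proof}

On a logarithmic scale, the inequality $V_x(A)\le1$ becomes the second alternative of \eqref{eq:nu}. We record the properties of $\nu_p$ that we need.

\begin{lemma}\label{lem:nu}
The number $\nu_p$ is well defined, is nondecreasing in $p$, and satisfies $\sqrt p-2\le\nu_p\le\sqrt p$.
\end{lemma}

\begin{proof}
Suppose that $\nu,y_1,\dots,y_p$ satisfy \eqref{eq:nu}, and write $S_k(\alpha)=\sum_{l>k}(\alpha-y_l)_+$. Once $S_k$ is positive, its slope is at least $1$. So if $S_k(\alpha)\ge\alpha$ holds for some $\alpha>0$, it holds for all larger $\alpha$.

Given $1\le\alpha<\nu$, take the largest $k$ with $y_k+1\le\alpha$. The first alternative of \eqref{eq:nu} fails for this $k$, so $S_k(\alpha)\ge\alpha$. Every $l>k$ has $\alpha-y_l<1$, and hence
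\[
\alpha\le\sum_{l\ge2:\ 0<\alpha-y_l<1}(\alpha-y_l).
\]
Integrating over $1\le\alpha<\nu$ gives $(\nu^2-1)/2\le(p-1)/2$, that is, $\nu\le\sqrt p$. Replacing each $y_k$ by $\min(y_k,\nu-1)$ preserves \eqref{eq:nu}, and $\nu=1$ is always allowed, so the maximum exists by compactness. Appending a large $y_{p+1}$ shows that $\nu_{p+1}\ge\nu_p$.

For the lower bound we may assume $p\ge9$. Take $\nu=\sqrt p-2$ and $y_k=(\sqrt k-2)_+$. If $k\ge4$ and $y_k+1<\nu$, then $(\sqrt k+1)^2<p$, so
\[
S_k(y_k+1)\ge\int_k^{(\sqrt k+1)^2}(\sqrt k+1-\sqrt t)\,dt-1=\sqrt k-\frac23\ge y_k+1.
\]
For $k\le3$ we have $y_k=y_4$, and the condition follows from the one for $k=4$.
\end{proof}

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that every Shellsort-type algorithm with at most $p$ distinct gaps in $[1,N/2]$ makes at least $cN^{1+1/\nu_p}\ge cN^{1+1/\sqrt p}$ swaps on some input.
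\end{theorem}

\begin{proof}
Assume $N\ge3$. The gap $1$ must occur, since no other gap changes the array $[2,1,3,\dots,N]$. As $\nu_p$ is nondecreasing, we may assume that the gaps in $[1,N/2]$ are exactly $1=h_1<\dots<h_p$. Take $\nu>\nu_p$, put $R=(N/2)^{1/\nu}$ and write $h_k=R^{y_k}$. Some $k$ violates \eqref{eq:nu}. With $A_0=Rh_k$, this says that
\[
A_0<N/2,\qquad A_0\prod_{l>k}\min(1,h_l/A_0)>1.
\]
Put $x=105h_k$ and $A=A_0/105$. Dropping factors that are at most $1$ gives $V_x(A_0)>1$.

Suppose that $R\ge105^2$, so that $A\ge x$. If at most one gap lies in $(x,A)$, then $V_x(A)\ge x\ge105$. If at least two do, then passing from $A_0$ to $A$ divides the leading factor of $V_x$ by $105$, multiplies at least two other factors by $105$, and removes only factors below $1$. So again $V_x(A)\ge105$. Theorem \ref{thm:res} now gives at least $NR/(1014\cdot105^2)$ swaps. If $R<105^2$ the same bound is trivial, because the reversed array needs $\lfloor N/2\rfloor$ swaps. Finally let $\nu$ decrease to $\nu_p$.
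\end{proof}

\begin{corollary}
The least worst-case number of comparisons of a Shellsort-type algorithm for length $N$ is $\Theta(N(\log N/\log\log N)^2)$.
\end{corollary}

\begin{proof}
The upper bound is theorem \ref{thm:alg}. The lower bound is that of \cite{PPS,Poonen}, and for definition \ref{def:type} it follows from theorem \ref{thm:lower}. Indeed, $p$ distinct gaps in $[1,N/2]$ cost at least $pN/2$ comparisons, while if $p\le(\log N/(2\log\log N))^2$ then $N^{1+1/\sqrt p}\ge N\log^2N$.
\end{proof}

It remains to show that ordinary Shellsort attains the exponent of theorem \ref{thm:lower}. Here the converse to resonance comes from the geometry of numbers, through the link between the Frobenius problem and covering radii due to Kannan \cite{Kannan}. We quote two results.
\begin{itemize}
\item[(S)] There are absolute constants $0<c_1\le1/2$ and $C_1\ge1$ such that for $Y\ge2$ and $X\ge Y^{C_1}$, at least $c_1X/\log Y$ integers in $(X,2X]$ have no prime factor $\le Y$. This follows from the fundamental lemma of the sieve \cite[Theorem 2.5]{HR} and Mertens' theorem.
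\item[(T)] If $\Lambda$ is a full lattice in $\mathbb R^d$ and every nonzero vector of its dual has Euclidean length at least $1/A$, then every point of $\mathbb R^d$ is within distance $dA/2$ of $\Lambda$. This is Banaszczyk's transference theorem \cite{Ban}.
\end{itemize}

\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ such that for all $N\ge2$ and $p\ge1$, ordinary Shellsort with some strictly decreasing sequence of at most $p$ gaps sorts every array with at most $Cp^CN^{1+1/\nu_p}$ comparisons.
\end{theorem}

\begin{proof}
Put $\nu=\nu_p$ and $R=N^{1/\nu}$, and take $y_1,\dots,y_p$ satisfying \eqref{eq:nu}. Deleting all but the last of the zeros preserves \eqref{eq:nu}. So, after decreasing $p$ if necessary while keeping $\nu$, we may assume that $y_k>0$ for $k\ge2$.

Let $Y=C_2p^3$ and $\lambda=(\log Y)/c_1\ge1$, where $C_2$ is an absolute integer constant large enough that $Y\ge48p^2\lambda^2$ for all $p$. Put $B=Y^{C_1}$ and $X_k=BR^{y_k}$. Let $h_1=1$. For $k\ge2$ choose $h_k$ independently and uniformly among the integers in $(X_k,2X_k]$ with no prime factor $\le Y$. By (S), $h_k$ takes any given value with probability at most $\lambda/X_k$. A prime $\ell$ therefore divides $h_k$ with probability at most $2\lambda/\ell$. So the gaps fail to be pairwise coprime with probability at most
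\[
\frac{p^2}2\sum_{\ell>Y}\frac{4\lambda^2}{\ell^2}\le\frac{2p^2\lambda^2}Y\le\frac14.
\]

Consider an index $k$ with $y_k+1<\nu$. The second alternative of \eqref{eq:nu} holds, so $k<p$ and $y_{k+1}<y_k+1$. Put
\[
q=h_{k+1},\qquad A=B^3R^{y_k+1},\qquad J=\{l\ge k+2:y_l<y_k+1\}.
\]
Then \eqref{eq:nu} reads
\begin{equation}\label{eq:J}
\sum_{l\in J}(y_k+1-y_l)\ge y_{k+1}>0,
\end{equation}
and in particular $J$ is nonempty. Call $k$ \emph{resonant} if some $1\le a<q$ satisfies $0<\|ah_l/q\|\le X_l/A$ for all $l\in J$.

Fix $q$ and $a$, and let $b$ be the reduced denominator of $a/q$. At most $2\varepsilon b$ residues $h$ modulo $b$ have $0<\|ah/q\|\le\varepsilon$. For $l\in J$ we have $b\le q\le2X_l$, so each residue occurs at most $3X_l/b$ times in $(X_l,2X_l]$. Thus $0<\|ah_l/q\|\le\varepsilon$ has probability at most $6\lambda\varepsilon$. By independence and \eqref{eq:J}, $k$ is resonant with probability at most
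\[
2X_{k+1}\prod_{l\in J}\frac{6\lambda X_l}A\le2B\Big(\frac{6\lambda}{B^2}\Big)^{|J|}\le\frac{12\lambda}B\le\frac1{4p}.
\]
We may therefore fix pairwise coprime gaps for which no index is resonant.

We claim that for every $k$, an array which is sorted for $h_{k+1},\dots,h_p$ has no inversion at distance $4p^2B^3Rh_k$ or more. Since $h_k\ge R^{y_k}$, this is trivial if $y_k+1\ge\nu$, for then $Rh_k\ge N$. Otherwise take $q,A,J$ as above and consider the lattice
\[
\Lambda=\Big\{(X_lm_l)_{l\in J}:\ m\in\Z^J,\ \sum_{l\in J}m_lh_l\equiv0\pmod q\Big\}.
\]
Its dual consists of the vectors $(\xi_l/X_l)_{l\in J}$ with $\xi_l\in ah_l/q+\Z$ for a common integer $0\le a<q$. If $a\ne0$, then no $\xi_l$ is an integer, by coprimality. As $k$ is not resonant, some $|\xi_l|/X_l$ then exceeds $1/A$. If $a=0$ and the vector is nonzero, then some $|\xi_l|/X_l\ge1/X_l\ge1/A$. By (T), every point is within distance $pA$ of $\Lambda$.

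Let $d\ge4p^2A$ be an integer. The vectors $(X_lm_l)$ with $\sum m_lh_l\equiv d\pmod q$ form a coset of $\Lambda$, which is nonempty by coprimality. Take one within distance $pA$ of $(pA,\dots,pA)$. It has $0\le X_lm_l\le2pA$ for all $l\in J$, so $0\le\sum m_lh_l\le4p^2A\le d$. Hence $d$ is a nonnegative integer combination of $q$ and the $h_l$ with $l\in J$, and the array is $d$-sorted. As $A\le B^3Rh_k$, the claim follows.

The gaps are distinct, being pairwise coprime with $h_k>1$ for $k\ge2$. Run Shellsort with them in decreasing order. Before the pass with gap $h$, take the largest index $k$ with $h_k\le h$. All of $h_{k+1},\dots,h_p$ exceed $h$, so the array is already sorted for them. By the claim each key is shifted past at most $4p^2B^3R$ earlier keys, and the pass makes at most $N(1+4p^2B^3R)$ comparisons. Since $B$ is polynomial in $p$, summing over the passes proves the theorem.
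\end{proof}

Theorems \ref{thm:lower} and \ref{thm:upper}, together with lemma \ref{lem:nu}, give our second main result.

\begin{corollary}
There are absolute constants $c,C>0$ such that for all $N\ge2$ and $p\ge1$,
\[
cN^{1+1/\nu_p}\le W(N,p)\le Cp^CN^{1+1/\nu_p}.
\]
In particular $W(N,p)=\Theta_p(N^{1+1/\nu_p})$ for fixed $p$. If $p\to\infty$ and $p=o((\log N/\log\log N)^2)$, then $W(N,p)=N^{1+(1+o(1))/\sqrt p}$.
\end{corollary}

For example, with $\lfloor\beta\log N\rfloor$ passes, where $\beta>0$ is fixed, the optimal worst-case cost is $N\exp\big((1+o(1))\sqrt{(\log N)/\beta}\big)$.

The numbers $\nu_p$ can be found by a recursion. Given $\nu$, choose $y_p,y_{p-1},\dots,y_1$ in turn, each as the least nonnegative number satisfying its own condition in \eqref{eq:nu}. Each choice is at most the preceding one. Lowering $y_l$ only helps the conditions with $k<l$, so these choices are termwise minimal. Hence $\nu\le\nu_p$ exactly when the recursion ends with $y_1=0$. The first values are below; the exponents for $p\le3$ also follow from classical arguments.
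\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|l}
p&\nu_p&1+1/\nu_p&(y_1,\dots,y_p)\\\hline
1,2&1&2&\text{all zero}\\
3&3/2&5/3&(0,\frac12,\frac12)\\
4&7/4&11/7&(0,\frac12,\frac34,\frac34)\\
5&23/12&35/23&(0,\frac13,\frac56,\frac{11}{12},\frac{11}{12})\\
6&19/9&28/19&(0,\frac13,\frac23,\frac{10}9,\frac{10}9,\frac{10}9)
\end{array}
\]

For ordinary Shellsort with no limit on the number of passes, the optimal worst-case cost still lies between the orders $N(\log N/\log\log N)^2$ and $N\log^2N$. Theorem \ref{thm:alg} shows that the lower bound cannot be raised by any argument which uses only the properties in definition \ref{def:type}.

\section*{Appendix: Proof of lemma \ref{lem:basic}}

\begin{proof}
(a) Swaps clearly preserve $f^*$. We have $\Phi(f)=\sum_ii\,(f^*(i)-f(i))$, because both sides vanish for $f=f^*$, both drop by $1$ when an adjacent pair $1,0$ is swapped, and such swaps lead from $f$ to $f^*$. It follows that a swap at distance $h$ lowers $\Phi$ by $h$.

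The number $M(f)$ counts the ones of $f$ to the left of the jump of $f^*$, and equally the zeros to the right of it. So $M$ does not increase when a $1$ moves right, and these ones and zeros form $M(f)^2$ inversions. For a step $e$ we have $\Delta(e,f^*)=|\sum_i(e(i)-f(i))|\le\Delta(f,e)$, and so $\Delta(f,f^*)\le2\Delta(f,e)$.

(b) We use the argument of Crandall and Tartar \cite{CT}. Let $T$ be the pass and $h$ its gap. When a bubble pass reaches the pair $(i,i+h)$, position $i$ holds $\max_{k\ge0}f(i-kh)$ and position $i+h$ still holds $f(i+h)$. So in this case
\[
(Tf)(i)=\min\Big(f(i+h),\ \max_{k\ge0}f(i-kh)\Big).
\]
An insertion pass sorts each residue class. In both cases $T$ commutes with translations, $f\le g$ implies $Tf\le Tg$, and $\sum_i(Tf-f)(i)=0$. Put $g(i)=f(i+d)$ and $u=\max(f,g)$. Then $Tu\ge\max(Tf,Tg)$, so
\[
\inv_d(Tf)=\sum_i(Tf-Tg)_+(i)\le\sum_i(Tu-Tg)(i)=\sum_i(u-g)(i)=\inv_d(f).
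\]

(c) By the description in (b), the bubble pass makes a swap at $(i,i+h)$ whenever $f(i)=1$ and $f(i+h)=0$. Each swap lowers $\Phi$ by $h$.

(d) This is the usual comparison of inversions with displacement \cite{DG}, in the form used in \cite{DW}. The pass makes at most $N$ comparisons, plus one for each inversion $i<j$ with $h\mid j-i$. Such an inversion has $j-i<(\sigma(i)-i)+(j-\sigma(j))$, so $j-i<2(\sigma(i)-i)$ or $j-i<2(j-\sigma(j))$. A given $i$ lies in at most $2(\sigma(i)-i)_+/h$ inversions of the first kind, and a given $j$ in at most $2(j-\sigma(j))_+/h$ of the second. The total is at most $\frac2h\sum_i|\sigma(i)-i|$. Finally, $f_v^*(i)=1$ exactly when $i>v$, so $f_v(i)\ne f_v^*(i)$ for exactly $|\sigma(i)-i|$ values of $v$. Thus $\sum_i|\sigma(i)-i|=2\sum_vM(f_v)$.
\end{proof}

\section*{Declaration of AI use}
The proofs and the text of this paper were produced by an AI model.

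\end{document}
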